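\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{\indent Theorem}[section]
\newtheorem{Prop}[Thm]{\indent Proposition}
\newtheorem{Lem}[Thm]{\indent Lemma}
\newtheorem{Cor}[Thm]{\indent Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{\indent Definition}
\newtheorem{Rem}[Thm]{\indent Remark}
\newtheorem{Ex}[Thm]{\indent Example}
\newtheorem{Over}[Thm]{\indent Overview}
\renewcommand{\qedsymbol}{\bf q.e.d.}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\FH}{\mathfrak{H}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\tD}{\widetilde{\Delta}}
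\newcommand{\ee}{\mathbf{e}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\PP}{\mathrm{PP}}
\newcommand{\sR}{\mathrm{sR}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Del}{Del}

\begin{document}

\title{Direct images of tautological classes on toroidal compactifications of the universal Abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that direct image along a toroidal compactification of the universal Abelian variety takes polynomials in the theta class and in piecewise polynomial classes to piecewise polynomial classes. This was conjectured by Bae, Feusi, Iribar L\'opez and Molcho, who established it in torus rank at most one. Our main result, Theorem~\ref{main}, holds in rational Chow groups, in every torus rank, over every field, and for all fibre powers of the universal family. It rests on a closed formula, which expresses the direct image of the exponential of a relatively ample theta class as an integral over a real torus.
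\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

This paper is concerned with the intersection theory of the \emph{universal principally polarized Abelian variety} $\CX_g \to \CA_g$. Let $\theta$ be the class of the polarization, taken symmetric and trivial along the zero section. The direct images of the powers of $\theta$ are as simple as possible: that of $\theta^g$ is $g!$, and all others vanish. This follows from the behaviour of $\theta$ under multiplication by integers \cite{DM}.

Now choose smooth \emph{toroidal compactifications}
\[
\pi: \overline{\CX}_g \longrightarrow \overline{\CA}_g \; .
\]
Multiplication by an integer is no longer a morphism, and the direct images of the higher powers of $\theta$ become non-trivial classes supported on the boundary. Each of the two spaces carries a ring of \emph{piecewise polynomial classes}, spanned by boundary strata decorated with Chern classes of their normal bundles. Following \cite{BFIM}, denote by $\sR(\overline{\CA}_g)$ this ring on the base, and by $\sR(\overline{\CX}_g)$ the ring generated by the piecewise polynomial classes upstairs and an extension of $\theta$. These are the \emph{small tautological rings}. Conjecture~1 of loc.\ cit.\ asserts that
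\[
\pi_* \, \sR(\overline{\CX}_g) \subset \sR(\overline{\CA}_g) \; .
\]

Our main result, Theorem~\ref{main}, proves this conjecture. It does not need the flatness of $\pi$ assumed there, and it applies to all the projections $\CX_g^{s+1} \to \CX_g^s$ between fibre powers. Its source is an explicit formula (Theorem~\ref{formula}). A relatively ample extension of $\theta$ is described by a convex piecewise linear function $\psi$. On a flat model, we show that
\[
\pi_* \exp(\theta_\psi) = \int_{\BR^g/\BZ^g} \exp h_\psi(\,\cdot\,,u) \, du \; .
\]
Here $h_\psi(\,\cdot\,,u)$ is a piecewise linear function on the fan of the base, given by a Legendre transform of $\psi$, and the right hand side is read as a piecewise polynomial class.

The best previous result is that of Bae, Feusi, Iribar L\'opez and Molcho \cite{BFIM}. They treat Mumford's partial compactification, where the torus rank is at most one, and they determine the tautological ring of the universal family completely in that case. They also announce forthcoming work on the conjecture, which we have not seen. Earlier computations in small torus rank are found in \cite{EG,EGH}. The method of \cite{BFIM} uses the Fourier transform and the rational multiplication maps, and relies on the explicit geometry of the boundary strata. Ours examines only the generic points of the boundary divisors of the base. This suffices because we first compute a vector bundle, namely the bundle of theta functions of level $m$, and only then pass to cycles, by letting $m$ tend to infinity.

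Several ingredients are borrowed. Riemann--Roch was applied to bundles of theta functions in \cite{FC,vdG}. The description of extensions of the theta bundle by conical functions, and the role of the Legendre transform, appear in \cite{BKK,BBHJ}. Describing a bundle by filtrations along divisors, and its Chern classes by their jumps, goes back to Klyachko \cite{Kl}; see also \cite{Pa,IS}. The passage from a sum over characters to an integral is the familiar one of Duistermaat--Heckman theory \cite{DH}.

Sections~\ref{S1} and \ref{S2} fix the notation and state the results. Sections~\ref{S3}--\ref{S5} provide the tools, and Section~\ref{S6} contains the proofs. A more detailed guide is given in Overview~\ref{over}.

\medskip
{\bf Notations and Conventions:}\quad
Chow groups have rational coefficients. We fix $g \ge 1$. We write $\BE$ for the Hodge bundle, $\omega = \det \BE$, and $\lambda_i = c_i(\BE)$. We put $\ee(t) = \exp(2\pi i t)$ and $Q[u] = {}^t u Q u$. The Siegel upper half space is denoted by $\FH_g$.

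\section{Toroidal compactifications and their tautological classes}
\label{S1}

We collect here the standard facts to be used later. For toroidal compactifications we refer to \cite[Chap.~IV, VI]{FC}, \cite{Pi} and \cite{La}.

Let $s \ge 0$. Over $\BC$, the fibre power $\CX_g^s$ is the quotient of $\FH_g \times (\BC^g)^s$ by $\Gamma_s = \Sp_{2g}(\BZ) \ltimes (\BZ^{2g})^s$. Let $C_s$ be the cone of all tuples $(Q,\ell_1,\dots,\ell_s)$, where $Q$ is a positive semi-definite $g \times g$ matrix with rational kernel, and $\ell_i \in Q\BR^g$. The lattice is that of tuples with integral entries. The group $\Lambda_s = \GL_g(\BZ) \ltimes (\BZ^g)^s$ acts by
\[
(Q,\ell_i) \longmapsto (AQ\,{}^t\!A, A\ell_i) \quad \text{and} \quad (Q,\ell_i) \longmapsto (Q,\ell_i + Qx_i) \; .
\]
By a \emph{fan} $\Sigma$ in $C_s$ we mean an admissible one. Thus it is $\Lambda_s$-invariant with finitely many orbits, and its cones map into those of an admissible decomposition of $C_0$. Its support $|\Sigma|$ may be smaller than $C_s$. A fan defines a partial toroidal compactification $Y_\Sigma$ of $\CX_g^s$. This is a Deligne--Mumford stack over $\BZ$ with normal fibres, and it is smooth if $\Sigma$ is.

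The boundary divisors $D_v$ correspond to the orbits of primitive generators $v$ of rays. Over $\BC$, a general point of $D_v$ has an analytic chart with coordinates $(q,y)$, in which $D_v = \{q=0\}$, and whose interior is parametrized by
\begin{equation} \label{chart}
\xi(y) + t v \in \FH_g \times (\BC^g)^s \; , \qquad q = \ee(t) \; , \qquad \operatorname{Im} t \gg 0 \; .
\end{equation}
Accordingly, $\ord_v f$ denotes the exponent $\nu$ such that $f(\xi + tv) = \ee(\nu t)(c(\xi) + o(1))$ as $\operatorname{Im} t \to \infty$, with $c$ not identically zero.

Let $\Sigma$ be smooth and $N \ge 3$. Using the same fan for the normal subgroup $\Gamma(N) \ltimes (N\BZ^{2g})^s$ of $\Gamma_s$, we obtain a finite flat cover
\[
r: Y_\Sigma(N) \longrightarrow Y_\Sigma \; .
\]
Its source is smooth, it is ramified to order $N$ along the boundary divisors, and $r^*$ is injective on Chow groups. Every stratum of $Y_\Sigma(N)$ is attached to a cone of $\Sigma$, after a change of coordinates by an element of $\Gamma_s$. For large $N$, the boundary of $Y_\Sigma(N)$ has \emph{simple} normal crossings. Indeed, two rays of a cone can only be identified if their generators are congruent modulo $N$, and there are finitely many orbits of cones. We call $\Sigma$ \emph{projective} if it is a sub-fan of a fan with support $C_s$ whose level covers are projective schemes.

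\medskip
Let $\PP(\Sigma)$ be the graded ring of $\Lambda_s$-invariant functions on $|\Sigma|$ which are rational polynomials on each cone. Its homogeneous parts are finite dimensional. For smooth $\Sigma$ there is a homomorphism of graded rings
\[
\Phi: \PP(\Sigma) \longrightarrow \CH^*(Y_\Sigma)
\]
\cite{Br,MPS}, which we extend to power series. It commutes with inverse image under refinements and level covers. It sends a piecewise linear function $\varphi$ to the divisor $\sum \varphi(v) D_v$. This last divisor is $\BQ$-Cartier on any fan, smooth or not, and we always denote its class by $\Phi(\varphi)$.

For a smooth variety with a simple normal crossings divisor $\bigcup D_i$, the map $\Phi$ is given as follows. The cones $\sigma_S$ correspond to the connected components $S$ of the intersections $\bigcap_{i \in I} D_i$, and have coordinates $x_i$, $i \in I$. Write $f_S \cdot \prod_{i \in I} x_i$ for the sum of those monomials of $f|_{\sigma_S}$ which involve all of these coordinates. Then
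\begin{equation} \label{Phi}
\Phi(f) = \sum_S f_S\bigl((D_i)_{i \in I}\bigr) \cap [S] \; .
\end{equation}

We shall use the following known property \cite{Br,MPS}. If $\beta: Y_{\Sigma'} \to Y_\Sigma$ is given by a refinement of smooth fans, then
\begin{equation} \label{blowdown}
\beta_* \, \Phi(\PP(\Sigma')) \subset \Phi(\PP(\Sigma)) \; .
\end{equation}
Indeed, $\PP$ is the Chow ring of the Artin fan, and $\beta$ is a flat base change of a proper morphism of Artin fans.

For $n \in \BZ^s$, let $\theta(n) \in \CH^1(\CX_g^s)$ be the inverse image of $\theta$ under $(z_i) \mapsto \sum n_i z_i$. By the theorem of the cube,
\[
\theta(n) = \sum_{i \le j} n_i n_j \eta_{ij} \; ,
\]
where the $\eta_{ii}$ are the theta classes of the factors and the other $\eta_{ij}$ are the Poincar\'e classes.

\begin{Def}
For smooth $\Sigma$, the \emph{small tautological ring} $\sR(Y_\Sigma)$ is the subring of $\CH^*(Y_\Sigma)$ generated by $\Phi(\PP(\Sigma))$ and by extensions of the $\eta_{ij}$.
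\end{Def}

Two extensions of a divisor class differ by some $\Phi(\varphi)$, so their choice is irrelevant. For $s = 0,1$ we recover the rings of \cite{BFIM}.

\medskip
We turn to the relative situation. Write the points of $C_{s+1}$ as $(b,\ell)$ with $b \in C_s$. The letter $Q$ denotes the first component of $b$, and $p$ the projection $(b,\ell) \mapsto b$. A fan $\tS$ in $C_{s+1}$ \emph{lies over} $\Sigma$ if its support is $p^{-1}|\Sigma|$ and each of its cones maps into a cone of $\Sigma$. We then have a proper representable morphism
\[
\pi: X = Y_{\tS} \longrightarrow B = Y_\Sigma \; .
\]
We call $\tS$ \emph{equidimensional} over $\Sigma$ if each cone maps \emph{onto} a cone. In that case the fibres of $\pi$ have dimension $g$ \cite[Lemma~4.1]{AK}.

From now on, $z$ is the coordinate on the last factor of $\CX_g^{s+1}$, and $\theta$ is the theta class of that factor. For even $m$, the class $m\theta$ is represented by the line bundle $L^m$ of Jacobi forms of weight $0$ and index $m/2$. Its local sections satisfy in particular
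\begin{equation} \label{jacobi}
f(\tau, z + \tau x + x') = \ee\bigl(-m(\tfrac12 \tau[x] + x \cdot z)\bigr) f(\tau,z) \qquad (x,x' \in \BZ^g) \; .
\end{equation}

\begin{Def}
A \emph{potential} on $\tS$ is a $\Lambda_s$-invariant function $\psi$, rational and linear on each cone, such that
\[
\psi(b,\ell + Qx) = \psi(b,\ell) + \ell \cdot x + \tfrac12 Q[x] \qquad (x \in \BZ^g) \; .
\]
\end{Def}

Let $m$ be even, and such that $m\psi$ is given by an integral linear form on each cone. The conditions
\[
\ord_v f + m\psi(v) \ge 0 \qquad \text{for all rays $v$ of $\tS$}
\]
are compatible with \eqref{jacobi}, and define an extension $L_{m\psi}$ of $L^m$ to a line bundle on $X$, defined over $\BZ$. Put $\theta_\psi = c_1(L_{m\psi})/m$. This class commutes with refinement, and $\theta_{\psi+\varphi} = \theta_\psi + \Phi(\varphi)$. If $\tS$ is smooth, every extension of $\theta$ is of the form $\theta_\psi$.

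We call $\psi$ \emph{ample} if $L_{m\psi}$ is $\pi$-ample over $\BZ$. Concretely, this means that $\psi$ is strictly convex on the fibres of $p$ with respect to $\tS$. For $s=0$, there exist fans with supports $C_0$ and $C_1$ admitting an ample potential \cite[VI.1]{FC}. By base change, the same is true for every $s$.

\section{Statement of the main result}
\label{S2}

The base field in this section is arbitrary.

\begin{Thm} \label{main}
Let $\Sigma$ be a smooth fan in $C_s$, and $\tS$ a smooth fan over it. Let $\pi: X \to B$ be the associated morphism. \\[0.2cm]
(a) For every potential $\psi$, every $f \in \PP(\tS)$ and every $k \ge 0$,
\[
\pi_* \bigl( \theta_\psi^k \cdot \Phi(f) \bigr) \in \Phi(\PP(\Sigma)) \; .
\]
(b) We have $\pi_* \, \sR(X) \subset \sR(B)$.
\end{Thm}

The case $s = 0$ is \cite[Conjecture~1]{BFIM}. To state the formula behind it, we need the following function.

\begin{Def} \label{defh}
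Let $\Sigma$ be smooth, and $\psi$ a potential on a fan $\tS$ over $\Sigma$. For the primitive generator $b$ of a ray of $\Sigma$, and $u \in \BR^g$, put
\[
h_\psi(b,u) = \tfrac12 Q[u] + \min_{\ell \in Q\BR^g} \bigl( \psi(b,\ell) + \ell \cdot u \bigr) \; .
\]
Extend $h_\psi(\,\cdot\,,u)$ linearly to each cone of $\Sigma$.
\end{Def}

On the fibre $Q\BR^g$, the function $\psi(b,\,\cdot\,)$ differs from a positive definite quadratic form by a periodic function. Hence the minimum exists. It is attained at a vertex of the polyhedral decomposition of the fibre, that is, on a ray of $\tS$. Substituting $\ell + Qx$ for $\ell$ shows that $h_\psi(b,u)$ is $\BZ^g$-periodic in $u$. It is continuous and piecewise quadratic in $u$, with rational coefficients on rational polyhedra. Moreover, $h_\psi$ is invariant under $\Lambda_s$ if we let $A \in \GL_g(\BZ)$ act on $u$ by ${}^t\!A^{-1}$. Therefore
\[
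I_k(\psi) := \int_{\BR^g/\BZ^g} h_\psi(\,\cdot\,,u)^k \, du
\]
is an element of $\PP^k(\Sigma)$.

\begin{Thm} \label{formula}
Let $\Sigma$ be smooth and projective. Let $\tS$ be equidimensional over $\Sigma$, not necessarily smooth, and let $\psi$ be an ample potential. Then for all $k \ge 0$,
\[
\pi_* \Bigl( \frac{\theta_\psi^{g+k}}{(g+k)!} \cap [X] \Bigr) = \frac{1}{k!} \, \Phi\bigl(I_k(\psi)\bigr) \qquad \text{in } \CH^k(B) \; .
\]
\end{Thm}

\begin{Cor} \label{lambda}
On every smooth toroidal compactification of $\CA_g$, the class $\lambda_g$ is piecewise polynomial.
\end{Cor}

In torus rank at most one, $\lambda_g$ was computed in \cite{EG} and \cite{BFIM}.

\begin{Ex}
(a) Consider Mumford's partial compactification, with boundary divisor $D \subset B$. The rays of $\tS$ are generated by the $(a\,{}^t\!a, ja)$, for $a \in \BZ^g$ primitive and $j \in \BZ$. The extension of $\theta$ which is trivial along the zero section has $\psi(a\,{}^t\!a, ja) = j^2/2$. Thus $h_\psi(a\,{}^t\!a,u)$ is half the square of the distance from $a \cdot u$ to $\BZ$, and
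\[
\pi_* \frac{\theta_\psi^{g+k}}{(g+k)!} = \frac{D^k}{8^k \, (2k+1) \, k!} \; .
\]
For $g = k = 1$, this is the classical relation $\pi_* \theta^2 = D/12 = \lambda_1$. \\[0.2cm]
(b) Let $\Sigma$ be a smooth projective refinement of the second Voronoi fan. Let $\tS$ be given by the domains of linearity, over the cones of $\Sigma$, of
\[
\psi(Q,\ell) = \max_{x \in \BZ^g} \bigl( -\ell \cdot x - \tfrac12 Q[x] \bigr) \; .
\]
This is the equidimensional Delaunay--Voronoi model \cite{Na,AN}, and $\psi$ is ample. Let $\Del_Q$ be the function which is affine on each Delaunay cell of $Q$ and equals $\frac12 Q[x]$ on $\BZ^g$. By Legendre duality, Theorem~\ref{formula} becomes, in all torus ranks,
\[
\pi_* \exp(\theta_\psi) = \Phi \Bigl( Q \mapsto \int_{\BR^g/\BZ^g} \exp\bigl( \tfrac12 Q[u] - \Del_Q(u) \bigr) \, du \Bigr) \; .
\]
\end{Ex}

\begin{Rem}
The proof of Theorem~\ref{main} is constructive. After refinement, every direct image occurring in (a) is a linear combination of coefficients of the polynomials $t \mapsto \Phi(I_k(\psi + \sum t_i \varphi_i))$. We do not address the other conjectures of \cite{BFIM}, nor the relations in the small tautological rings.
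\end{Rem}

\begin{Over} \label{over}
The central object is the sheaf $\pi_* L_{m\psi}$. On a level cover of the interior of $B$, it is trivialized by the classical theta series, up to a twist by a square root of $\omega$. Its extension across a boundary divisor is then described by a \emph{constant} filtration of the space of theta series. In any given cusp, the basis of theta series splits all these filtrations at once.

In Section~\ref{S3}, we show that a bundle of this kind has piecewise polynomial Chern character. In Section~\ref{S4}, we compute the filtrations. Their jumps are the values of $m h_\psi$ at the $m$-torsion points of $\BR^g/\BZ^g$, up to rounding (Theorem~\ref{bundle}). Comparing leading terms in $m$ with those given by Riemann--Roch yields Theorem~\ref{formula}.

To deduce Theorem~\ref{main}, we refine the fans so that Theorem~\ref{formula} applies and $f$ becomes a polynomial in piecewise linear functions (Section~\ref{S5}). We then let $\psi$ vary in the ample cone.
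\end{Over}

\section{Chern characters of filtered trivial bundles}
\label{S3}

Let $Y$ be a smooth quasi-projective variety, and $D = \bigcup D_i$ a simple normal crossings divisor. Let $V$ be a finite dimensional vector space, equipped for each $i$ with a finite descending filtration $F_i^\bullet$. Define $\CF \subset V \otimes \CO_Y(*D)$ as the sheaf of those sections which, at the generic point of each $D_i$, lie in $\sum_j F_i^j \otimes \CO_Y(jD_i)$.

We say that the filtrations are \emph{split along the strata} if the following holds. For each connected component $S$ of an intersection $\bigcap_{i \in I} D_i$, there are a basis $(e_a)$ of $V$ and integers $w_i(a)$, $i \in I$, such that $F_i^j$ is spanned by the $e_a$ with $w_i(a) \ge j$. Near a point of $S$ lying on no further $D_i$, we then have
\begin{equation} \label{split}
\CF = \bigoplus_a \CO_Y\Bigl( \sum_{i \in I} w_i(a) D_i \Bigr) e_a \; .
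\end{equation}
In particular, $\CF$ is locally free. The family of vectors $(w_i(a))_{i \in I}$ is determined up to order by the dimensions of the intersections $\bigcap_{i \in I} F_i^{j_i}$. Hence the formula
\[
f_\CF|_{\sigma_S} = \sum_a \exp\Bigl( \sum_{i \in I} w_i(a) x_i \Bigr)
\]
defines a piecewise power series. The next statement is a variant of the formulae of \cite{Kl,Pa,IS}.

\begin{Prop} \label{filtered}
If the filtrations are split along the strata, then $\ch(\CF) = \Phi(f_\CF)$.
\end{Prop}

\begin{proof}
We use induction on $\dim Y$, and for fixed $Y$ on the sum over $i$ of the differences between the largest and the smallest jump of $F_i^\bullet$. If each filtration has a single jump $w_i$, then $\CF = V \otimes \CO_Y(\sum w_i D_i)$. The claim is then true because $\Phi$ is a ring homomorphism.

Otherwise, choose $i$ such that $F_i^\bullet$ has at least two jumps, and let $j$ be the largest. Replacing $F_i^j$ by $0$ gives a subsheaf $\CF' \subset \CF$, to which the induction hypothesis applies. Let $\iota: D_i \hookrightarrow Y$ be the inclusion. Let $\CG$ be the bundle on $D_i$ attached to the space $F_i^j$, with the filtrations $F_k^\bullet \cap F_i^j$ along the components of $D_i \cap D_k$. These are again split along the strata.

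Taking the leading coefficient along $D_i$ gives a sequence
\[
0 \longrightarrow \CF' \longrightarrow \CF \longrightarrow \iota_* \CG \otimes \CO_Y(jD_i) \longrightarrow 0 \; ,
\]
which is exact by \eqref{split}. Riemann--Roch for $\iota$ and the induction hypothesis for $\CG$ give
\[
\ch(\CF) - \ch(\CF') = \frac{e^{jD_i} - e^{(j-1)D_i}}{D_i} \cdot \iota_* \Phi(f_\CG) \; .
\]
On the other hand, $f_\CF - f_{\CF'}$ equals $(e^{jx_i} - e^{(j-1)x_i}) f_\CG$ on the cones containing the $i$-th ray, and vanishes on all other cones. By \eqref{Phi}, its image under $\Phi$ is the same class.
\end{proof}

\section{Degeneration of theta bundles}
\label{S4}

In this section the base field is $\BC$. We assume that $\Sigma$ is smooth and projective, and that $\tS$ is equidimensional over it. We fix a potential $\psi$, not necessarily ample, and an even integer $m > 0$ for which $L_{m\psi}$ is defined. Put
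\[
\CE = \pi_* L_{m\psi} \; , \qquad T_m = m^{-1}\BZ^g / \BZ^g \; .
\]
Since $X$ is normal and $\pi$ is equidimensional, sections of $\CE$ extend across subsets of codimension two of $B$. Thus $\CE$ is reflexive.

Let $b$ be the primitive generator of a ray of $\Sigma$, and $a \in T_m$. Because $m$ is even, the class of $\frac m2 Q[a]$ modulo $\BZ$ is well defined. Let $w_m(b,a)$ be the largest element of $\frac m2 Q[a] + \BZ$ not exceeding $m h_\psi(b,a)$. Thus
\begin{equation} \label{round}
m h_\psi(b,a) - 1 < w_m(b,a) \le m h_\psi(b,a) \; .
\end{equation}
Extend $w_m(\,\cdot\,,a)$ linearly to the cones of $\Sigma$.

\begin{Thm} \label{bundle}
The sheaf $\CE$ is locally free, and
\[
\ch(\CE) = e^{-\lambda_1/2} \cdot \Phi \Bigl( \sum_{a \in T_m} \exp w_m(\,\cdot\,,a) \Bigr) \; .
\]
\end{Thm}

Two lemmata prepare the proof. Consider the theta series
\[
\vartheta_a(\tau,z) = \sum_{u \in a + \BZ^g} \ee\bigl( m(\tfrac12 \tau[u] + u \cdot z) \bigr) \qquad (a \in T_m) \; .
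\]
For each $\tau$, they form a basis of the space of holomorphic solutions of \eqref{jacobi}.

\begin{Lem} \label{local}
In a chart \eqref{chart} at a general point of the divisor $D_b \subset B$, the sheaf $\CE$ is free with basis
\[
q^{-w_m(b,a)} \, \vartheta_a \qquad (a \in T_m) \; .
\]
\end{Lem}

\begin{proof}
In this chart we have $\tau = \tau_0(y) + tQ$. The substitution $t \mapsto t+1$ multiplies $\vartheta_a$ by $\ee(\frac m2 Q[a])$. Hence the functions in the statement are single valued, and form a basis of $\CE$ away from $q=0$. The meromorphic sections of $\CE$ are therefore the sums
\[
f = \sum_a c_a \vartheta_a \; ,
\]
where $c_a$ is $q^{-\frac m2 Q[a]}$ times a function of $(q,y)$ which is meromorphic along $q=0$. Let $\nu_a \in -\frac m2 Q[a] + \BZ$ be the order of $c_a$ in $q$, with $\nu_a = \infty$ if $c_a = 0$.

The divisors of $X$ above $D_b$ correspond to the rays of $\tS$ with generator $v = (kb,\ell)$, for some $k \ge 1$. We claim that
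\begin{equation} \label{order}
\ord_v f = \min_{a} \, \min_{u \in a + \BZ^g} \Bigl( k\nu_a + m\bigl( \tfrac k2 Q[u] + \ell \cdot u \bigr) \Bigr) \; .
\end{equation}
Indeed, expand $f$ as a sum over $a$ and $u$, and move the argument in the direction $v$. The term indexed by $(a,u)$ has the order written in the bracket. This expression depends only on $u$ modulo the kernel of $Q$, and it tends to infinity on $\BR^g/\ker Q$. So the minimum is attained. The terms attaining it contribute a convergent Fourier series in $z$. Their frequencies $mu$ are pairwise distinct, and their coefficients are non-zero for general $y$. Hence they do not cancel, which proves \eqref{order}.

As $X$ is normal, $f$ is a section of $\CE$ if and only if $\ord_v f + m\psi(v) \ge 0$ for all these $v$. Dividing by $k$, this means that
\[
\nu_a \ge -m \bigl( \tfrac12 Q[u] + \psi(b,\ell/k) + (\ell/k) \cdot u \bigr)
\]
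for all $a$, all $u \in a + \BZ^g$ and all $v$. The points $\ell/k$ are the vertices of the decomposition of the fibre over $b$. By Definition~\ref{defh} and the periodicity of $h_\psi$, the condition reads $\nu_a \ge -m h_\psi(b,a)$. Since $\nu_a \in -\frac m2 Q[a] + \BZ$, this is equivalent to $\nu_a \ge -w_m(b,a)$.
\end{proof}

Now let $N$ be a multiple of $2m$, so large that the boundary of $B_N = Y_\Sigma(N)$ has simple normal crossings. Let $r: B_N \to B$ be the level cover.

\begin{Lem} \label{frame}
There are a line bundle $K$ on $B_N$ with $c_1(K) = \lambda_1/2$, a vector space $V$, and an isomorphism
\[
V \otimes \CO \cong K \otimes r^*\CE
\]
over the interior of $B_N$, with the following property. Near any boundary stratum, in the coordinates attaching it to a cone of $\Sigma$, there is a local generator of $K$ in terms of which $V$ is the constant span of the $\vartheta_a$.
\end{Lem}

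\begin{proof}
We use the classical transformation formula \cite[Chap.~II, V]{Ig}. For $\gamma \in \Sp_{2g}(\BZ)$ with lower blocks $(c,d)$, it says that
\begin{multline*}
\vartheta_a\bigl(\gamma\tau, {}^t(c\tau+d)^{-1}z\bigr) \\
= \det(c\tau+d)^{1/2} \, \ee\bigl( \tfrac m2 \, {}^t\!z (c\tau+d)^{-1} c z \bigr) \sum_{a'} R(\gamma)_{aa'} \, \vartheta_{a'}(\tau,z) \; .
\end{multline*}
The matrix $R(\gamma)$ is constant and invertible. For $\gamma \in \Gamma(N)$ it is a scalar, and an eighth root of unity. The exponential factor is the factor of automorphy of $L^m$.

It follows that $R(\gamma)\det(c\tau+d)^{1/2}$ is a scalar factor of automorphy for $\Gamma(N)$. It defines a line bundle $K$ on the interior of $B_N$, with $K^8 \cong \omega^4$. The $\vartheta_a$ form a global basis of $K \otimes r^*\CE$ there. Let $V$ be their span.

Change coordinates by an element of $\Gamma_s$, and multiply the trivialization of $K$ on the universal cover by the corresponding square root of $\det(c\tau+d)$. By the transformation formula, $V$ is again the span of the $\vartheta_a$ in the new coordinates. The $\vartheta_a$ are invariant under translation of $\tau$ by symmetric integral matrices divisible by $N$. Hence the new trivialization of $K$ is single valued in the toroidal chart. Its eighth power is a constant multiple of the standard generator of the extension of $\omega^4$. These trivializations therefore extend $K$ to $B_N$, with $K^8 \cong \omega^4$.

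The same construction works on any complete smooth projective toroidal compactification, and the $\vartheta_a$ are meromorphic along its boundary. By GAGA, all the data are algebraic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bundle}]
By Lemma~\ref{frame}, we may view $K \otimes r^*\CE$ as a subsheaf of $V \otimes \CO(*D)$, where $D$ is the boundary of $B_N$. It is reflexive, because $r$ is flat.

Let $D_i$ be a component of $D$. Define $F_i^j \subset V$ as the space of those vectors which, as sections of $K \otimes r^*\CE$, vanish to order at least $j$ along $D_i$. Choose coordinates attaching $D_i$ to a ray $b$ of $\Sigma$. Then $q^{1/N}$ is a local equation of $D_i$. By Lemma~\ref{local}, the space $F_i^j$ is spanned by the $\vartheta_a$ with $N w_m(b,a) \ge j$. Note that the numbers $N w_m(b,a)$ are integers.

The same lemma shows that $K \otimes r^*\CE$ agrees, at the generic point of $D_i$, with the sheaf $\CF$ attached in Section~\ref{S3} to these filtrations.

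Now consider a stratum of $B_N$, and coordinates attaching it to a cone $\sigma$. The divisors through the stratum correspond to the rays of $\sigma$, all in these \emph{same} coordinates. Hence the single basis $(\vartheta_a)$ splits all of their filtrations. So the filtrations are split along the strata, and $\CF$ is locally free. Two reflexive subsheaves of $V \otimes \CO(*D)$ which agree in codimension one are equal. Thus
\[
K \otimes r^*\CE = \CF \; .
\]
In particular, $\CE$ is locally free.

At level $N$, the primitive generator of the ray of $b$ is $Nb$. Therefore $f_\CF$ is the inverse image of the $\Lambda_s$-invariant function $\sum_a \exp w_m(\,\cdot\,,a)$. Proposition~\ref{filtered} now gives the desired formula after application of $r^*$, and $r^*$ is injective.
\end{proof}

\section{Refinements of fans}
\label{S5}

The two statements of this section are combinatorial, and of a standard kind; compare \cite{AK} and \cite[Chap.~9]{Pi}.

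\begin{Lem} \label{linear}
Every smooth fan has a smooth refinement on which the ring $\PP$ is generated by piecewise linear functions.
\end{Lem}

\begin{proof}
Take the second barycentric subdivision. In the first subdivision, label each ray by the dimension of the cone of which it is the barycentre. The labels are invariant under the group, and the rays of any cone have distinct labels.

A cone of the second subdivision is a chain $\kappa_1 \subset \dots \subset \kappa_n$ of cones of the first. Its rays lie in distinct orbits. These orbits determine the orbit of $\kappa_n$ and the labels occurring in each $\kappa_i$. Hence they determine the orbit of the chain.

For each orbit of rays, consider the piecewise linear function equal to $1$ on the primitive generators in that orbit, and to $0$ on all others. By what precedes, the monomials in these functions span $\PP$.
\end{proof}

\begin{Lem} \label{flatten}
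Let $\tS$ lie over $\Sigma$. There are refinements $\Sigma'$ of $\Sigma$ and $\tS'$ of $\tS$ such that $\Sigma'$ is smooth and projective, and $\tS'$ is equidimensional over $\Sigma'$ and carries an ample potential.
\end{Lem}

\begin{proof}
We first make an observation, valid for all $s$. Let $\Delta$ be a fan with support $C_s$, and let finitely many rational polyhedral cones in $C_s$ be given. Then $\Delta$ has a refinement in which each of the given cones is a union of cones, and which admits a boundary divisor that is relatively ample over $Y_\Delta$.

To see this, pass to the barycentric subdivision of $\Delta$. It is a sequence of equivariant star subdivisions, hence admits such a divisor. The functions $x = (x_1,\dots,x_n)$ attached to its orbits of rays, as in the previous proof, embed each of its cones linearly into $\BR^n$. By reduction theory, each of the given cones is covered by finitely many cones of the subdivision. Within these, it is cut out by finitely many inequalities $H_j(x) \ge 0$, with $H_j$ rational and linear. The invariant function $\sum_j |H_j(x)|$ is convex on each cone, and its domains of linearity give the desired refinement.

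Now start from fans $\Delta$ and $\tD$, with supports $C_s$ and $C_{s+1}$, carrying an ample potential. Apply the observation to $\tD$ and to representatives of the cones of $\tS$. Adding to the potential a small multiple of the piecewise linear function of the relatively ample divisor, we obtain an ample potential $\psi'$ on a refinement $\tD'$ of $\tD$. The cones of $\tS$ are unions of cones of $\tD'$.

Next apply the observation to $\Delta$, and to representatives of the cones of $\Sigma$ and of the images $p(\kappa)$, $\kappa \in \tD'$. Refine the result to a smooth projective fan \cite[Chap.~9]{Pi}, and let $\Sigma'$ be its restriction to $|\Sigma|$. Put
\[
\tS' = \{ \kappa \cap p^{-1}(\sigma) \; : \; \kappa \in \tD', \ \sigma \in \Sigma' \} \; .
\]
This fan refines $\tS$. The image $p(\kappa) \cap \sigma$ of one of its cones is a convex union of faces of $\sigma$, hence a face. So $\tS'$ is equidimensional over $\Sigma'$. Finally, $Y_{\tS'}$ is finite over $Y_{\tD'} \times_{Y_\Delta} Y_{\Sigma'}$, so $\psi'$ remains ample.
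\end{proof}

\section{Proof of the main result}
\label{S6}

\begin{proof}[Proof of Theorem~\ref{formula}]
Suppose first that the base field is $\BC$. Let $m$ run through the large multiples of a fixed even integer for which $L_{m\psi}$ is defined. Since $\psi$ is ample, the higher direct images of $L_{m\psi}$ vanish.

We apply the Riemann--Roch theorem for possibly singular schemes \cite[Thm.~18.3]{Fu}. To do so, we make the finite flat base change to one fixed level cover of $B$. The base is then a smooth quasi-projective variety, and $\pi$ is a projective morphism of schemes. Keeping the same letters, we get
\[
\ch(\pi_* L_{m\psi}) = \Td(B)^{-1} \cdot \pi_* \bigl( e^{m\theta_\psi} \cap ([X] + \text{terms of lower dimension}) \bigr) \; .
\]
Thus $\ch_k(\pi_* L_{m\psi})$ is a polynomial in $m$ of degree at most $g+k$. The coefficient of $m^{g+k}$ is the left hand side of the asserted formula.

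On the other hand, Theorem~\ref{bundle} gives
\[
\ch_k(\pi_* L_{m\psi}) = \sum_{j=0}^k \frac{(-\lambda_1/2)^{k-j}}{(k-j)! \, j!} \; \Phi \Bigl( \sum_{a \in T_m} w_m(\,\cdot\,,a)^j \Bigr) \; .
\]
By \eqref{round} and the convergence of Riemann sums,
\[
\lim_{m \to \infty} m^{-g-j} \sum_{a \in T_m} w_m(\,\cdot\,,a)^j = I_j(\psi)
\]
in the finite dimensional space $\PP^j(\Sigma) \otimes \BR$.

All classes occurring in the two expressions for $\ch_k$ lie in a finite dimensional subspace of the Chow group which does not depend on $m$. We may therefore divide by $m^{g+k}$ and pass to the limit in the real span of that subspace. Only the term $j=k$ of the second expression survives, and it tends to $\Phi(I_k(\psi))/k!$. This proves the formula over $\BC$.

Both sides are defined over $\BQ$, and extension of the base field is injective on rational Chow groups. So the formula holds over $\BQ$.

For characteristic $l > 0$, pass to a level cover of level prime to $l$, and apply the specialization homomorphism \cite[20.3]{Fu}. It commutes with proper direct images and with Chern classes. The stack $X$ and the strata of $B$ are toroidal over $\BZ$, so their classes specialize to the corresponding classes in characteristic $l$. Hence the formula specializes. By base change, it holds over every field.
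\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) By Lemma~\ref{linear}, we may replace $\tS$ by a smooth refinement and assume that $f$ is a polynomial in piecewise linear functions $\varphi_1,\dots,\varphi_n$. By the projection formula, this does not change the direct image.

Choose $\Sigma'$, $\tS'$ and an ample potential $\psi'$ as in Lemma~\ref{flatten}. We obtain a commutative square
\[
\begin{array}{ccc}
X' & \longrightarrow & X \\
{\scriptstyle \pi'}\big\downarrow & & \big\downarrow{\scriptstyle \pi} \\
B' & \stackrel{\beta}{\longrightarrow} & B
\end{array}
\]
whose horizontal arrows are proper and birational. Put $\varphi_0 = \psi - \psi'$. This is an invariant piecewise linear function on $\tS'$.

The inverse image of $\theta_\psi^k \Phi(f)$ on $X'$ is a polynomial in $\theta_{\psi'}$ and $\Phi(\varphi_0),\dots,\Phi(\varphi_n)$. By \eqref{blowdown}, it is enough to show that for every monomial $M$ in these classes,
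\[
\pi'_*(M \cap [X']) \in \Phi(\PP(\Sigma')) \; .
\]

Let $d$ be the degree of $M$. For all sufficiently small $t \in \BQ^{n+1}$, the potential $\psi' + \sum t_i \varphi_i$ is ample. Hence
\[
\pi'_* \Bigl( \bigl( \theta_{\psi'} + \textstyle\sum_i t_i \Phi(\varphi_i) \bigr)^d \cap [X'] \Bigr) \in \Phi(\PP(\Sigma')) \; .
\]
For $d \ge g$ this is Theorem~\ref{formula}, and for $d<g$ the class vanishes for reasons of dimension. The class is a polynomial in $t$, and it takes values in the subspace $\Phi(\PP(\Sigma'))$ on a Zariski dense set. So all its coefficients lie in that subspace. One of them is a non-zero multiple of $\pi'_*(M \cap [X'])$.

\medskip
(b) Choose extensions $\bar\eta_{ij}$ to $X$ of the classes $\eta_{ij}$, in such a way that those with $j \le s$ come from $B$. By the projection formula, it suffices to treat the products of some $\Phi(f)$ with a monomial in $\bar\eta_{1,s+1},\dots,\bar\eta_{s+1,s+1}$. For $n \in \BZ^s$, put
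\[
\delta(n) = \bar\eta_{s+1,s+1} + \sum_{i \le s} n_i \bar\eta_{i,s+1} \; , \qquad
\varepsilon(n) = \sum_{i \le j \le s} n_i n_j \bar\eta_{ij} \; .
\]
Then $\delta(n) + \varepsilon(n)$ extends the class $\theta(n,1)$, and $\varepsilon(n)$ comes from $\sR(B)$.

The map $z_{s+1} \mapsto z_{s+1} + \sum n_i z_i$ is an automorphism of $\CX_g^{s+1}$ over $\CX_g^s$. It identifies $X$ with the stack attached to another smooth fan over $\Sigma$. Under this identification, piecewise polynomials correspond to piecewise polynomials, and $\theta(n,1)$ corresponds to $\theta$. By (a), applied to the new fan,
\[
\pi_* \bigl( (\delta(n) + \varepsilon(n))^k \, \Phi(f) \bigr) \in \Phi(\PP(\Sigma))
\]
for all $k$ and $f$. By the binomial and projection formulae, it follows that
\[
\pi_* \bigl( \delta(n)^k \, \Phi(f) \bigr) \in \sR(B) \; .
\]
This holds for all $n \in \BZ^s$. Taking the coefficients of this polynomial in $n$, we obtain all the required monomials of degree $k$.
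\end{proof}

\begin{proof}[Proof of Corollary~\ref{lambda}]
By \eqref{blowdown}, we may refine the fan of $B$. By specialization, we may work in characteristic zero. According to \cite[Thm.~VI.1.1]{FC}, we may then choose a smooth $X$ over $B$ whose relative logarithmic tangent bundle is $\pi^*\BE^\vee$, and such that $R^i\pi_*\CO_X = \bigwedge^i \BE^\vee$.

On a smooth toroidal stack, the Todd classes of the tangent bundle and of the logarithmic tangent bundle differ by the factor $\Phi(\prod_i x_i/(1-e^{-x_i}))$. Hence the relative Todd class of $\pi$ is $\pi^*\Td(\BE^\vee) \cdot \Phi(f)$, for a piecewise power series $f$. Riemann--Roch for $\CO_X$ gives
\[
\lambda_g \cdot \Td(\BE)^{-1} = \sum_i (-1)^i \ch\bigl( \textstyle\bigwedge^i \BE^\vee \bigr) = \Td(\BE^\vee) \cdot \pi_* \Phi(f) \; .
\]
By \cite{EV}, the Chern classes of $\BE \oplus \BE^\vee$ vanish on $B$, so $\Td(\BE)\Td(\BE^\vee) = 1$. Thus $\lambda_g = \pi_*\Phi(f)$. This class is piecewise polynomial by Theorem~\ref{main}~(a).
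\end{proof}

\begin{thebibliography}{BFIM}

\bibitem[AK]{AK} D.~Abramovich, K.~Karu, \emph{Weak semistable reduction in characteristic $0$}, Invent.\ Math.\ {\bf 139} (2000).

\bibitem[AN]{AN} V.~Alexeev, I.~Nakamura, \emph{On Mumford's construction of degenerating abelian varieties}, Tohoku Math.\ J.\ {\bf 51} (1999).

\bibitem[BFIM]{BFIM} Y.~Bae, J.~Feusi, A.~Iribar L\'opez, S.~Molcho, \emph{Weight decomposition for toroidal abelian fibrations}, arXiv:2608.14337.

\bibitem[BBHJ]{BBHJ} A.M.~Botero, J.I.~Burgos Gil, D.~Holmes, R.~de Jong, \emph{Rings of Siegel--Jacobi forms of bounded relative index are not finitely generated}, Duke Math.\ J.\ {\bf 173} (2024).

\bibitem[Br]{Br} M.~Brion, \emph{Piecewise polynomial functions, convex polytopes and enumerative geometry}, Banach Center Publ.\ {\bf 36} (1996).

\bibitem[BKK]{BKK} J.I.~Burgos Gil, J.~Kramer, U.~K\"uhn, \emph{The singularities of the invariant metric on the Jacobi line bundle}, in: Recent advances in Hodge theory, Cambridge Univ.\ Press (2016).

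\bibitem[DM]{DM} C.~Deninger, J.~Murre, \emph{Motivic decomposition of abelian schemes and the Fourier transform}, J.\ reine angew.\ Math.\ {\bf 422} (1991).

\bibitem[DH]{DH} J.J.~Duistermaat, G.J.~Heckman, \emph{On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent.\ Math.\ {\bf 69} (1982).

\bibitem[EG]{EG} T.~Ekedahl, G.~van der Geer, \emph{Cycles representing the top Chern class of the Hodge bundle on the moduli space of abelian varieties}, Duke Math.\ J.\ {\bf 129} (2005).

\bibitem[EGH]{EGH} C.~Erdenberger, S.~Grushevsky, K.~Hulek, \emph{Some intersection numbers of divisors on toroidal compactifications of $\CA_g$}, J.\ Algebraic Geom.\ {\bf 19} (2010).

\bibitem[EV]{EV} H.~Esnault, E.~Viehweg, \emph{Chern classes of Gauss--Manin bundles of weight $1$ vanish}, $K$-Theory {\bf 26} (2002).

\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of Abelian varieties}, Springer (1990).

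\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer (1998).

\bibitem[vdG]{vdG} G.~van der Geer, \emph{Cycles on the moduli space of abelian varieties}, in: Moduli of curves and abelian varieties, Vieweg (1999).

\bibitem[Ig]{Ig} J.~Igusa, \emph{Theta functions}, Springer (1972).

\bibitem[IS]{IS} J.~Iyer, C.~Simpson, \emph{The Chern character of a parabolic bundle, and a parabolic corollary of Reznikov's theorem}, Progr.\ Math.\ {\bf 265} (2008).

\bibitem[Kl]{Kl} A.A.~Klyachko, \emph{Equivariant bundles on toral varieties}, Math.\ USSR Izv.\ {\bf 35} (1990).

\bibitem[La]{La} K.-W.~Lan, \emph{Toroidal compactifications of PEL-type Kuga families}, Algebra Number Theory {\bf 6} (2012).

\bibitem[MPS]{MPS} S.~Molcho, R.~Pandharipande, J.~Schmitt, \emph{The Hodge bundle, the universal $0$-section, and the log Chow ring of the moduli space of curves}, Compos.\ Math.\ {\bf 159} (2023).

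\bibitem[Na]{Na} Y.~Namikawa, \emph{A new compactification of the Siegel space and degeneration of Abelian varieties I, II}, Math.\ Ann.\ {\bf 221} (1976).

\bibitem[Pa]{Pa} S.~Payne, \emph{Equivariant Chow cohomology of toric varieties}, Math.\ Res.\ Lett.\ {\bf 13} (2006).

\bibitem[Pi]{Pi} R.~Pink, \emph{Arithmetical compactification of mixed Shimura varieties}, Bonner Math.\ Schriften {\bf 209} (1990).

\end{thebibliography}

\end{document}
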